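# On the decay of correlations in non-planar Ising models on $\mathbb Z^2$ at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the ordered phase of the nearest-neighbor Ising model on $\mathbb Z^2$, the truncated two-point function decays like $|x|^{-2}e^{-\nu(x)}$, in violation of the Ornstein–Zernike law $|x|^{-1/2}e^{-\nu(x)}$. Ott and Velenik (2019) asked for the prefactor when the interaction is non-planar, in which case the Ornstein–Zernike law was expected to return. We find the prefactor in every direction for the low temperature model with weak diagonal couplings, and show that this expectation is false. The prefactor is always $|x|^{-2}$ near the axes. Above an asymptotically explicit value of the diagonal coupling there is a critical direction, with prefactor $|x|^{-1}$, beyond which it is $|x|^{-1/2}$. The same holds after adding any sufficiently weak symmetric ferromagnetic couplings of finite range. We also show that the correlation length of a finite-range ferromagnet can fail to be analytic in the temperature deep inside the ordered phase.

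## 1. Introduction

Consider the Ising ferromagnet on $\mathbb Z^2$ with coupling $\beta$ between nearest neighbors and coupling $K\ge0$ across the diagonals of each unit square. In a finite box, with all spins outside it equal to $+1$, a configuration $\sigma$ has probability proportional to

$$\exp\Big(-\beta\sum_{|x-x'|=1}\mathbf 1_{\{\sigma_x\ne\sigma_{x'}\}}-K\sum_{|x-x'|=\sqrt2}\mathbf 1_{\{\sigma_x\ne\sigma_{x'}\}}\Big),\tag{1.1}$$

where the sums run over unordered pairs. Write $\langle\cdot\rangle$ for the infinite-volume limit. The truncated two-point function and the inverse correlation length are

$$G(x)=\langle\sigma_0\sigma_x\rangle-\langle\sigma_0\rangle^2,\qquad \nu(x)=-\lim_{n\to\infty}\tfrac1n\log G(\lfloor nx\rfloor).$$

For $K>0$ the diagonal bonds cross, and (1.1) is the simplest non-planar model on $\mathbb Z^2$.

The Ornstein–Zernike law states that, away from criticality, $G(x)$ has order $|x|^{-(d-1)/2}e^{-\nu(x)}$ in dimension $d$. For finite-range ferromagnets it was proved above the critical temperature by Campanino, Ioffe and Velenik [6], and in a nonzero field by Ott [16]. Bricmont and Fröhlich [3] treated low temperatures for $d\ge3$. The ordered phase in two dimensions is the classical exception.

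**Theorem** (Wu [18], Cheng and Wu [7]). *If $K=0$ and $\beta>\beta_c$, then $G(x)$ has order $|x|^{-2}e^{-\nu(x)}$.*

Abraham [1] and Fisher [11] explained the exponent as follows. Two distant spins are correlated through a long minus droplet containing both, whose two sides behave like random walks that avoid each other. The midpoint of the walks forms a bridge, contributing $|x|^{-1/2}$. Their distance forms an excursion, contributing $|x|^{-3/2}$. In planar percolation and random-cluster models, this repulsion was established by Campanino, Ioffe and Louidor [5] and by D'Alimonte [8]; see also Dober, Glazman and Ott [10].

Further-neighbor couplings make the two sides attract. Expansions going back to Fisher and Camp [12] suggest that they can then bind into a single walk. Ott and Velenik [17, §6] pose the problem of finding the order of the prefactor for non-planar interactions on $\mathbb Z^2$ at $\beta>\beta_c$, and add: "It is expected that one recovers OZ behavior in this case." Ott [16] describes the finite-range case as wide open.

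Our main result solves this problem for (1.1) when $\beta$ is large and $K/\beta$ is small. By symmetry it suffices to consider slopes $\rho\in[0,1]$. Put

$$\Theta(K)=e^{2K}-1-e^{-2K}-e^{-4K}.$$

**Theorem 1.1.** *There exist $\beta_0,J_0>0$ such that, whenever $\beta\ge\beta_0$ and $0\le K\le J_0\beta$, there is a critical slope $\rho_*\in(0,1]\cup\{\infty\}$ with the following property. For every $\rho\in[0,1]$ there is $\psi(\rho)>0$ such that, if $x=(n,m)$ with $n\to\infty$ and $m-\rho n$ bounded, then*

$$G(x)=(\psi(\rho)+o(1))\,e^{-\nu(x)}\times\begin{cases}n^{-2}&\text{if }\rho<\rho_*,\\ n^{-1}&\text{if }\rho=\rho_*,\\ n^{-1/2}&\text{if }\rho>\rho_*.\end{cases}\tag{1.2}$$

*If $\rho_*<\infty$, then $|\rho_*+\rho_*^{-1}-\Theta(K)|\le e^{-\beta/2}$. If $\rho_*=\infty$, then $\Theta(K)\le2+e^{-\beta/2}$.*

The function $\Theta$ is increasing and equals $2$ at $K_*=0.609\ldots$, where $e^{K_*}$ is the real root of $s^3=s^2+s+1$. For fixed $K<K_*$ and large $\beta$, the Ornstein–Zernike law therefore fails in every direction. For fixed $K>K_*$ and large $\beta$, all three exponents occur in one Gibbs state. Along the axes the law fails throughout the range of the theorem.

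To see why the direction matters, suppose that the slope $\rho$ is small. Each side of the droplet makes a vertical jump at a rate of about $\rho$, which sets the strength of the entropic repulsion. The diagonal coupling rewards a contact between the sides by a factor of about $e^{2K}$. However, a contact requires both sides to jump at once. Binding thus requires $e^{2K}\rho^2$ to exceed $\rho$.

The strategy of the proof comes from the work of Caddeo, Kim and Lubetzky [4] on Solid-On-Solid level lines. Using cluster expansion and the Ornstein–Zernike decomposition of [6], they reduce a contour near a wall to an effective random walk. The no-pinning theorem of Ioffe, Shlosman and Toninelli [15] then lets them show that this walk is an excursion. We apply this scheme to the width of the droplet, so that each side plays the role of the wall for the other.

Two features prevent us from using the results of [4, 15] directly. Truncating the correlation produces weights of both signs, and the contact interaction is not small. We show that the leading part of the effective walk is an explicit function of the transfer matrix of the classical pinning model [11]. We then control the signed remainder analytically, uniformly in the direction and across the pinning transition.

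Ott and Velenik [17, §6] also ask whether the inverse correlation length is analytic away from the critical point. D'Alimonte and Gassmann [9] recently proved analyticity for subcritical random-cluster and Potts models. It is known to fail for certain interactions of infinite range [2]. Our second result shows that it can fail for finite range as well.

**Theorem 1.2.** *Fix $0<J\le J_0$ and let $K=J\beta$. If $x$ is not on a coordinate axis, then $\beta\mapsto\nu(x)$ is not real-analytic on $(\beta_0,\infty)$.*

Finally, Theorem 1.1 is not tied to the particular interaction graph in (1.1).

**Theorem 1.3.** *For every $R\ge2$ there is $C_R$ such that Theorem 1.1 remains true after adding couplings $K_{x-x'}\in[0,e^{-C_R\beta}]$ for $2\le\|x-x'\|_\infty\le R$, provided they are invariant under the symmetries of $\mathbb Z^2$.*

These results concern low temperatures and weak further-neighbor couplings. They do not identify the exponent for every finite-range interaction, nor up to $\beta_c$.

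**Question 1.4.** Is the exponent one of $2$, $1$, $\frac12$ for every finite-range ferromagnet on $\mathbb Z^2$ and every $\beta>\beta_c$?

Section 2 derives a renewal equation for $G$. Section 3 deduces Theorem 1.1 from a local limit theorem, Proposition 3.1. Section 4 solves the effective walk, and Section 5 uses the solution to prove that proposition. Theorems 1.2 and 1.3 are proved in Section 6.

## 2. Cluster expansion, irreducible pieces, and the renewal equation

Throughout, $\beta\ge\beta_0$ and $0\le K\le J_0\beta$, and

$$t=e^{-\beta},\qquad E=e^{2K},\qquad c=E-1,\qquad y=t/E,\qquad\delta=\tfrac1{100}.$$

The letter $C$ denotes absolute constants. We write $A\lesssim B$, $B\gtrsim A$ or $A=O(B)$ to mean $|A|\le CE^CB$. Since $E\le e^{2J_0\beta}$, a quantity that is $O(y^s)$ with $s>0$ can be made uniformly small by taking $J_0$ small and $\beta_0$ large. We use this finitely many times.

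### 2.1. Contours and cluster expansion

The dual edges separating unequal nearest neighbors form a graph with even degrees. Its connected components are the *contours*. Two diagonal bonds cross at each dual vertex. Two, one or none of them join unequal spins, according as a contour goes straight, turns, or has degree four there.

Hence (1.1) equals $\prod_\gamma\operatorname{wt}(\gamma)$, where $\operatorname{wt}(\gamma)$ has a factor $t$ per edge, $E^{-1}$ per straight vertex and $E^{-1/2}$ per turn. Let $H$ and $V$ count horizontal and vertical edges. A vertex factor is at most the product of $E^{1/2}$ per incident horizontal edge and $E^{-1/2}$ per incident vertical edge, so

$$\operatorname{wt}(\gamma)\le(E^2y)^{H(\gamma)}y^{V(\gamma)}.\tag{2.1}$$

In the *intersection graph* of a finite multiset $X$ of contours, two members are adjacent if they share a vertex. We call $X$ a *cluster* if this graph is connected. Let $\phi(X)$ be the sum of $(-1)^{\#\text{edges}}$ over its connected spanning subgraphs, let $X!$ be the product of the factorials of the multiplicities, and put

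$$\Phi(X)=\frac{\phi(X)}{X!}\prod_{\gamma\in X}\operatorname{wt}(\gamma).$$

We also view $X$ as the multigraph obtained by superposing its members. *Column* $n$ is the line $\{n\}\times\mathbb R$. We say that $X$ *encloses* the site $(n,m)$ if an odd number of its edges cross column $n$ above height $m$.

Set $\epsilon_x(X)=-1$ if $X$ encloses $x$, and $\epsilon_x(X)=1$ otherwise. Then $\sigma_x=\prod_\gamma\epsilon_x(\gamma)$. The cluster expansion [14, Ch. 5], whose convergence is verified in Appendix A, gives

$$\log\Big\langle\prod_{x\in S}\sigma_x\Big\rangle=\sum_X\Phi(X)\Big(\prod_{x\in S}\epsilon_x(X)-1\Big).$$

It follows that

$$G(x)=\langle\sigma_0\rangle^2\big(e^{4F(x)}-1\big),\qquad F(x)=\sum_{X\text{ encloses }0\text{ and }x}\Phi(X).\tag{2.2}$$

Since $F(x)\to0$ as $x\to\infty$, it suffices to find the asymptotics of $F$.

### 2.2. Pieces and weight factorization

A column is *simple* for $X$ if exactly two edges cross it, counted with multiplicity. By parity they belong to the same member of $X$. Cutting them at their midpoints creates half-edges, which we call *ends*. An end has weight $\sqrt t$ and contributes $\frac12$ to $H$.

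A *piece* is the multiset obtained by restricting the members of a cluster to one side of a simple column, or to the strip between two simple columns. Its members that have ends are its *roots*. By parity, a piece in a half-plane has one connected root. A piece in a strip has either

- one root, each component of which contains a left end and a right end; or
- two connected roots, one containing both left ends and the other both right ends.

Conversely, take roots of these types, with even degrees, together with contours in the same region. If the intersection graph is connected, they form a piece, as one sees by closing off the ends with vertical segments.

Define $\Phi$ for pieces by the same formula as for clusters. The member crossing a simple column is a cut vertex of the intersection graph and has multiplicity one. Both $\phi$ and $X!$ therefore factorize there. Thus pieces with matching ends can be glued freely, and **$\Phi$ is multiplicative under gluing**.

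The following estimate is proved in Appendix A.

**Lemma 2.1.** *There is an absolute constant $t_0\in(0,1)$ such that*

$$\sum_X\frac{|\phi(X)|}{X!}\,t_0^{H(X)}\,0.9^{V(X)}\le C.$$

*The sum may run over all clusters containing a given vertex, or over all pieces in a given strip or half-plane with given ends on one side.*

### 2.3. The renewal equation

For complex $v$, let $q_\pm=ye^{\pm v}$ and $q=q(v)=q_++q_-=2y\cosh v$. Define

$$F_n(v)=y^{-2n}\sum_{m\in\mathbb Z}F(n,m)e^{2vm},\qquad\widehat F(z,v)=\sum_{n\ge0}F_n(v)z^n.$$

Matrices will be indexed by the gap $r\in\{1,2,\dots\}$ between two ends. Let $\mathsf J(r,r')=\mathbf 1_{\{|r-r'|=1\}}$. If $g(\zeta+\zeta^{-1})=\sum_{j\in\mathbb Z}g_j\zeta^j$, the reflection principle gives

$$g(\mathsf J)(r,r')=g_{r-r'}-g_{r+r'}.\tag{2.3}$$

Set

$$\varphi(\xi)=\frac{1+c^2q^2+cq\xi}{1+q^2-q\xi},\qquad\mathsf f=(q^{r-1})_{r\ge1},\qquad\mathsf M_0(q)=\varphi(\mathsf J)+c^2Eq^2\,\mathsf f\mathsf f^{\top}.$$

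**Proposition 2.2.** *For $|q|<\frac34$ and small $|z|$,*

$$\widehat F=F^\circ+(ty)^2\,\mathsf L^{\top}(1-\mathsf M)^{-1}\mathsf L,\qquad\mathsf M=z\mathsf M_0(q)+g(\mathsf J)+\mathsf R.\tag{2.4}$$

*Here $F^\circ,\mathsf L,g,\mathsf R$ are analytic in $(z,q)$ on $\{|z|<2,\ |q|<\frac34\}$ and real for real arguments. On this domain,*

$$|g_j|\lesssim y^2e^{-\delta|j|},\qquad|\mathsf R(r,r')|\lesssim y^2e^{-\delta(r+r')},\qquad|\mathsf L(r)-\mathsf f(r)|\lesssim ye^{-\delta r}.\tag{2.5}$$

*Proof.* **Step 1: decomposition.** Consider the clusters enclosing $0$ and $(n,m)$. Let $F^\circ$ be the contribution to $\widehat F$ of those with no simple column in $[0,n]$. Cut each of the others at all its simple columns in $[0,n]$.

The first piece lies to the left of a column $\ell\ge0$, encloses $0$, and has no simple column in $[0,\ell)$. If its ends are at heights $a<b$, give it the weight $\Phi\,(z/y^2)^\ell e^{v(a+b)}$. Let $ty\,\mathsf L(r)$ be the total weight of such pieces with $b-a=r$. The last piece is a first piece rotated by $\pi$.

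Each intermediate piece is *irreducible*: it has no simple column in its interior. If it has width $\ell$, left ends $a<b$ and right ends $a'<b'$, give it the weight $\Phi\,(z/y^2)^\ell e^{v(a'+b'-a-b)}$. Let $\mathsf M(r,r')$ be the total weight, modulo translations, of those with $b-a=r$ and $b'-a'=r'$.

Multiplicativity gives the first identity in (2.4), with absolute convergence for small $|z|$ by the bounds below. By reflection, all these sums are invariant under $e^v\mapsto e^{-v}$. They are therefore functions of $q$.

**Step 2: bounds.** In each of the above weights, the exponent of $e^v$ is at most $V$ in absolute value. Indeed:

- For an intermediate piece, join the left ends at one new vertex and the right ends at another. An Euler circuit splits into two trails from the left ends to the right ends. Hence $|a'+b'-a-b|\le V$ and $|r'-r|\le V$.
- A first piece is covered by a trail from one end to the other that visits both positive and negative heights. Hence $|a+b|\le V$ and $r\le V$.
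- For a cluster in $F^\circ$, an Euler circuit gives $2|m|\le V$. Also, the cluster crosses column $0$ at a height in $[-V,V]$.

Since $q_+q_-=y^2$, we have $|q_\pm|\le0.76$. By (2.1), each weight is in modulus at most the corresponding summand in Lemma 2.1 times

$$e^{-3\delta V}\,2^{-H}\,(4E^2/t_0)^H\,y^{H-2\ell},\tag{2.6}$$

where $\ell=n$ in the case of $F^\circ$.

A column that is crossed but not simple is crossed at least four times. Thus $H\ge4(n+1)$ in $F^\circ$, and its series converges uniformly. An irreducible piece of width $\ell\ge2$ has $H\ge4\ell-2\ge6$, so $H-2\ell\ge H/2-1$. For any given left ends we obtain

$$\sum_{\text{irreducible pieces, }\ell\ge2}|\text{weight}|\;e^{3\delta V}\lesssim y^2.\tag{2.7}$$

For a first piece, $H$ is odd and at least $4\ell+1$. If $H>1$, then $H-2\ell\ge\max(3,H/2)$. Such pieces contribute $O(ye^{-\delta r})$ to $\mathsf L(r)$.

**Step 3: wide pieces at a large gap.** Suppose that an irreducible piece has $\ell\ge2$ and $V<r$. Its two left ends cannot be connected to each other. Its multigraph thus has exactly two components, which we call *strands*, each with one left end and one right end.

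Conversely, two strands with $V$ vertical edges in total are disjoint when their left ends are placed at any distance $r>V$. The weight and irreducibility of the resulting piece depend neither on $r$ nor on which strand is on top.

Let $g'_j$ be the total weight of these irreducible pairs of strands, over all $V$, that change the gap by $j$. Exchanging the strands gives $g'_j=g'_{-j}$. Letting $r\to\infty$ shows that (2.7) also holds for pairs of strands, so $|g'_j|\lesssim y^2e^{-\delta|j|}$.

The contribution of widths $\ell\ge2$ to $\mathsf M(r,r')$ differs from $g'_{r'-r}$ only by terms with $V\ge r$. For those, $r+r'\le3V$. By (2.3) and (2.7), this contribution equals $g'(\mathsf J)(r,r')+O(y^2e^{-\delta(r+r')})$.

**Step 4: narrow pieces.** A piece of width one consists of roots only, and exists only if $[a,b]$ meets $[a',b']$. There are then two such pieces. One has a single root, with vertical edges $[a,b]\triangle[a',b']$. The other has two roots, with vertical edges $[a,b]$ and $[a',b']$, and has $\phi=-1$.

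Let $k(0)=1$ and $k(j)=Ey^{|j|}$ for $j\ne0$. The sum of $\Phi/y^2$ over the two pieces is

$$\begin{cases}k(a'-a)k(b'-b)-E^2y^{r+r'}&\text{if the intervals share an edge,}\\ (E^3-E^2)\,y^{r+r'}&\text{if they share only a point,}\\ 0&\text{if they are disjoint.}\end{cases}$$

In all three cases this is a determinant of Karlin–McGregor type plus a contact term:

$$k(a'-a)k(b'-b)-k(b'-a)k(a'-b)+c^2Ey^{r+r'}\mathbf 1_{\{a'=b\text{ or }b'=a\}}.\tag{2.8}$$

Width one therefore contributes

$$z\big[\mu_{r'-r}-\mu_{r+r'}+c^2E(q_+^{r+r'}+q_-^{r+r'})\big],\qquad\mu_j=\sum_ik(i)k(i+j)e^{v(2i+j)},$$

to $\mathsf M(r,r')$. The first pieces with $H=1$ contribute $\sum_{i=0}^{r-1}q_+^{r-1-i}q_-^i$ to $\mathsf L(r)$.

Since $k(\pm j)e^{\pm vj}=Eq_\pm^j$ for $j>0$, each of these terms is a symmetric analytic function $f(q_+,q_-)$ on the bidisc of radius $0.8$. The difference $f(q_+,q_-)-f(q_++q_-,0)$ vanishes on both coordinate axes. At our values, one of $|q_\pm|$ is at most $y$. The Schwarz lemma then bounds the difference by $C|q_+q_-|\sup|f|=Cy^2\sup|f|$.

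So we may replace $(q_+,q_-)$ by $(q,0)$, with errors of the form allowed in (2.5). After this replacement, the contribution to $\mathsf L$ is $\mathsf f$, and

$$\sum_j\mu_j\zeta^j=\frac{(1+cq\zeta)(1+cq/\zeta)}{(1-q\zeta)(1-q/\zeta)}=\varphi(\zeta+\zeta^{-1}).$$

The contribution to $\mathsf M$ is then $z\mathsf M_0(q)$. ∎

## 3. Proof of Theorem 1.1 modulo Proposition 3.1

Define $v_1>0$ by $q(v_1)=\frac23$. Write $u=\log q$ and

$$\alpha(q)=\frac{c^2q}{1+cEq^2},\qquad\rho_0(q)=\frac{cq}{1+cq}+\frac q{1-q}.$$

As Section 4 will show, $\alpha$ is the pinning parameter of the effective walk, and $\rho_0$ is its slope when it is not pinned. The next proposition provides their exact counterparts.

**Proposition 3.1.** *There are real-analytic functions $\tilde\alpha,\Lambda_{\rm b}$ and a $C^1$ function $\Lambda$ on $[0,v_1]$ with the following properties.*

*(i) We have $\tilde\alpha=\alpha(q)(1+\varepsilon)$, where $\varepsilon$ and its first two derivatives in $u$ are $O(y)$. Also, $\frac12\Lambda_{\rm b}'(v)=(1+O(y))\rho_0(q)\tanh v$ and $\Lambda_{\rm b}''>0$.*

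*(ii) The function $\Lambda$ is strictly convex. It equals $\Lambda_{\rm b}$ where $\tilde\alpha\le1$, and exceeds $\Lambda_{\rm b}$ where $\tilde\alpha>1$. Both $\Lambda'$ and $\Lambda_{\rm b}'$ vanish at $0$ and are at least $\frac52$ at $v_1$.*

*(iii) Fix $v\in[0,v_1]$ and let $\rho=\frac12\Lambda'(v)$. Let $p=2$, $1$ or $\frac12$ according as $\tilde\alpha(v)$ is less than, equal to or greater than $1$. As $n\to\infty$ with $m-\rho n$ bounded,*

$$n^p\,y^{-2n}e^{2vm-n\Lambda(v)}F(n,m)$$

*converges to a finite positive limit that depends only on $\beta,K,v$.*

*Proof of Theorem 1.1.* By (ii), the map $v\mapsto\rho=\frac12\Lambda'(v)$ is an increasing homeomorphism onto an interval $[0,\rho_1]$ with $\rho_1\ge\frac54$. By (iii) and (2.2),

$$\nu(1,\rho)=-2\log y+2v\rho-\Lambda(v).\tag{3.1}$$

This is a Legendre transform, so it is $C^1$ in $\rho$ with derivative $2v$. For $\rho\le1$ and bounded $m-\rho n$, it follows that

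$$\nu(n,m)=-2n\log y+2vm-n\Lambda(v)+o(1).$$

Thus $G(x)\sim\psi(\rho)n^{-p}e^{-\nu(x)}$ with $p=p(\rho)$ as in (iii). Since $G(n,m)=G(m,n)$, (iii) also gives

$$p(\rho)=p(1/\rho)\qquad\text{whenever }\rho,1/\rho\in[0,\rho_1].\tag{3.2}$$

It remains to describe the set $I$ of slopes in $[0,\rho_1]$ at which $\tilde\alpha\ge1$. If $I$ is empty, put $\rho_*=\infty$. This is the case when $c\le2$, because

$$\alpha\le\frac{c^{3/2}}{2\sqrt{1+c}}\le\sqrt{2/3}\qquad\text{for }c\le2.\tag{3.3}$$

Suppose now that $I\ne\emptyset$, so that $c>2$. The function

$$1/\alpha=c^{-2}e^{-u}+(E/c)\,e^u$$

equals its second derivative in $u$ and dominates the modulus of its first. By (i), $1/\tilde\alpha$ is strictly convex in $u$. Hence $I$ is a closed interval, and $\tilde\alpha>1$ in its interior. Moreover $0\notin I$, since $\alpha(2y)=O(y)$.

We claim that $\max I\ge\frac45$. This is clear if $\max I=\rho_1$. Otherwise, at that slope we have $1/\tilde\alpha=1$ and $\partial_u(1/\tilde\alpha)\ge0$. Adding these relations gives $2Eq/c\ge1-O(y)$, so $q\ge\frac13-O(y)$. By (ii), $\Lambda'=\Lambda_{\rm b}'$ at this point. Then (i) shows that the slope is at least $\frac25+\frac12-O(y)$, which proves the claim.

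By the claim and (3.2), $I$ contains a pair of reciprocal slopes, and hence contains $1$. Let $\rho_*=\min I\in(0,1]$; there $\tilde\alpha=1$. If $\rho_*<1$, then (3.2) shows that $I$ extends beyond $1$, so $\tilde\alpha>1$ on $(\rho_*,1]$. This proves (1.2).

To locate $\rho_*$ we use the following identity, which is checked by clearing denominators:

$$\rho_0+\frac1{\rho_0}-\Theta(K)=\Big(\frac1\alpha-1\Big)\frac{c^2(E+c^2q+cq^2)}{E^2(1+cq)(1-q)}.\tag{3.4}$$

If $\rho_*<\infty$, then at the corresponding $v$ we have $\alpha=1+O(y)$, and so $q\ge\alpha/c^2\gtrsim1$. Hence $\tanh v=1-O(y^2)$ and $\rho_*=(1+O(y))\rho_0(q)$. Now (3.4) gives $\rho_*+\rho_*^{-1}=\Theta(K)+O(y)$.

Suppose finally that $\rho_*=\infty$. If $c\le2$, then $\Theta(K)<2$. If $c>2$, take $q=1/(1+\sqrt E)$, where $\rho_0=1$ and $1/\alpha\ge1-O(y)$. Then (3.4) gives $\Theta(K)\le2+O(y)$. In both estimates the error $O(y)$ is at most $e^{-\beta/2}$. ∎

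## 4. The effective random walk and its pinning transition

Let $\mathsf e=(1,0,0,\dots)^\top$, and put

$$\mathsf J_\alpha=\mathsf J+\alpha(q)\,\mathsf e\mathsf e^\top,\qquad\mathsf D=1+q^2-q\mathsf J_\alpha.$$

The matrix $\mathsf J_\alpha$ describes a nearest-neighbor walk on the half-line with a reward $\alpha$ at the wall.

**Lemma 4.1.** *Let $0<|q|<\frac34$ and $\operatorname{Re}q^2\ge0$. Then $\mathsf D$ is invertible on $\ell^2$, $\mathsf D\mathsf f=(1-q\alpha)\mathsf e$, and $\mathsf M_0(q)=\varphi(\mathsf J_\alpha)$. If $z=1/\varphi(\xi)$, then*

$$\mathsf D(1-z\mathsf M_0)=q(1+cz)(\xi-\mathsf J_\alpha).\tag{4.1}$$

*Proof.* The matrix $\mathsf D_0=1+q^2-q\mathsf J$ is invertible, and $\mathsf D_0\mathsf f=\mathsf e$. Moreover,

$$1-q\alpha=\frac{1+cq^2}{1+cEq^2},\qquad\text{so}\qquad|1-q\alpha|\gtrsim1.\tag{4.2}$$

The rank-one inversion formula gives

$$\mathsf D^{-1}=\mathsf D_0^{-1}+\frac{q\alpha}{1-q\alpha}\,\mathsf f\mathsf f^\top=\mathsf D_0^{-1}+\frac{c^2q^2}{1+cq^2}\,\mathsf f\mathsf f^\top.$$

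Since $\varphi(\xi)=-c+E(1+cq^2)/(1+q^2-q\xi)$, this yields $\varphi(\mathsf J_\alpha)=\mathsf M_0$. Multiplying out gives (4.1). ∎

Now let $q\in[2y,\frac23]$ be real, and set

$$\zeta_\alpha=\min(1,1/\alpha),\qquad\xi_\alpha=\zeta_\alpha+\zeta_\alpha^{-1},\qquad\lambda=\varphi(\xi_\alpha).$$

The positive vector $\mathsf w=(\zeta_\alpha^r)_{r\ge1}$ satisfies $\mathsf J_\alpha\mathsf w\le\xi_\alpha\mathsf w$. By the Schur test, the spectrum of $\mathsf J_\alpha$ lies in $[-2,\xi_\alpha]$. As $q\alpha<1$, we have $\xi_\alpha<q+q^{-1}$. Thus $\mathsf M_0$ is self-adjoint with spectrum in $[0,\lambda]$, and $1\le\lambda\lesssim1$.

The two possible forms of $\lambda$ will give rise to a branch point and to a pole, respectively:

$$\lambda_{\rm b}=\varphi(2)=\Big(\frac{1+cq}{1-q}\Big)^2,\qquad\lambda_{\rm p}=\varphi(\alpha+\alpha^{-1})=B\,\frac{1+Aq^2}{1-Bq^2}.$$

Here $A=c+c^2+c^3$ and $B=c/(c-1)$. We use $\lambda_{\rm p}$ only when $\alpha\ge0.9$. In that case $c>2$ by (3.3), so $A>14$ and $1<B<2$; also $q\gtrsim1$. Writing $h_\bullet(u)=\log\lambda_\bullet$ for $\bullet\in\{\rm b,p\}$, direct differentiation gives

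$$h_{\rm b}'=2\rho_0(q),\qquad h_{\rm p}'=\frac{2Aq^2}{1+Aq^2}+\frac{2Bq^2}{1-Bq^2},\qquad h_\bullet'\gtrsim q,\qquad h_\bullet''\gtrsim q.\tag{4.3}$$

We will also need a quantitative form of aperiodicity.

**Lemma 4.2.** *Let $v\in[0,v_1]$, $q_0=q(v)$ and $|\theta|\le\pi/2$. Then $\lambda(q_0)-\|\mathsf M_0(q(v+i\theta))\|\gtrsim q_0\theta^2$.*

*Proof.* Put $k_0=1$, and put $k_j=Eq^j$, $k_{-j}=0$ for $j>0$. Setting $(q_+,q_-)=(q,0)$ in the tilted form of (2.8) gives

$$\mathsf M_0(q)(r,r')=\sum_{0\le j<r}k_jk_{j+r'-r}+cE^2q^{r+r'}.$$

So $\mathsf M_0(q)=1+Eq\mathsf J+\cdots$ is a power series whose coefficients are symmetric matrices with nonnegative entries.

For $q=q(v+i\theta)$ we have $|q|\le q_0$ and $\operatorname{Re}q=q_0\cos\theta$. Expand $\mathsf M_0(q)^*\mathsf M_0(q)$ and keep its two linear terms together. Its entries are then bounded in modulus by those of

$$\mathsf M_0(q_0)^2-2Eq_0(1-\cos\theta)\,\mathsf J.$$

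At $q_0$, the Taylor coefficients of $\varphi$ are nonnegative, so $\mathsf M_0(q_0)\mathsf w\le\lambda\mathsf w$. Also $\mathsf J\mathsf w\ge\zeta_\alpha\mathsf w$. The Schur test yields

$$\|\mathsf M_0(q)\|^2\le\lambda^2-2E\zeta_\alpha q_0(1-\cos\theta).$$

This suffices, since $\zeta_\alpha\gtrsim1$ and $\lambda\lesssim1$. ∎

## 5. Proof of Proposition 3.1 via perturbation on the half-line

The effective walk jumps at a rate $q\ge2y$, up to powers of $E$, whereas the error in $\mathsf M$ is $O(y^2)$. This margin makes the argument uniform up to the axis.

Fix $v\in[0,v_1]$, and let $q_0=q(v)$ and $\alpha_0=\alpha(q_0)$. The quantities $\zeta_\alpha,\xi_\alpha,\lambda$ are evaluated at $q_0$. Choose small absolute constants $\epsilon_1\ll\epsilon_0$, and define

$$\mathcal Q=\{|q-q_0|\le\epsilon_1q_0\},\qquad\mathcal Z_{\rm b}=\{|\zeta-1|\le4\epsilon_0\},\qquad\mathcal Z_{\rm p}=\{|\alpha_0\zeta-1|\le\epsilon_0/2\}.$$

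The last disc is used only when $\alpha_0>1+\epsilon_0$. On $\mathcal Q$ we have $|\alpha(q)-\alpha_0|\le C\epsilon_1\alpha_0$.

### 5.1. Reduction to a scalar function

**Lemma 5.1.** *Let $\mathcal Z$ be either disc. There are analytic functions $\Xi(\xi,q)=\xi+O(y)$ and, on $\mathcal Z\times\mathcal Q$,*

$$\Delta(\zeta,q)=1-\alpha(q)\big(\zeta+O(y)\big),\qquad N(\zeta,q)=\frac{(1-q\alpha)\zeta}{1-q\zeta}+O(y),$$

*all real for real arguments, with the following property. Let $z=z(\zeta,q)=1/\varphi\big(\Xi(\zeta+\zeta^{-1},q)\big)$. If $|\zeta|<1$ and $\Delta\ne0$, then $1-\mathsf M$ is invertible on $\ell^2$ and*

$$\mathsf L^\top(1-\mathsf M)^{-1}\mathsf L=\frac{N(\zeta,q)}{q(1+cz)\,\Delta(\zeta,q)}.\tag{5.1}$$

*For $\mathcal Z_{\rm p}$ we have $\Xi(\xi,q)=\xi$. For $\mathcal Z_{\rm b}$, the function $\Xi$ is defined for $|\xi-2|\le\epsilon_0$, and $\Xi,\Delta,N$ do not depend on the base point $q_0$.*

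*Proof.* Let $q\in\mathcal Q$, and let $z=1/\varphi(\xi')$ with $\xi'$ within relative distance $C\epsilon_0$ of $2$ or of $\xi_\alpha$. The three terms of $1+c^2q^2+cq\xi'$ have small arguments, and $|1+q^2-q\xi'|\le1+C\epsilon_0$. Hence $|z|<2$, and

$$|1+cz|=\Big|\frac{E(1+cq^2)}{1+c^2q^2+cq\xi'}\Big|\gtrsim1.$$

By (2.4) and (4.1),

$$\frac{\mathsf D(1-\mathsf M)}{q(1+cz)}=\xi'-\mathsf J-\tilde g(\mathsf J)-\alpha\,\mathsf e\mathsf e^\top-\tilde{\mathsf R},\qquad\tilde g(s)=\frac{(1+q^2-qs)\,g(s)}{q(1+cz)}.\tag{5.2}$$

As $|q|\ge y$, (2.5) gives $|\tilde g_j|\lesssim ye^{-\delta|j|}$ and $|\tilde{\mathsf R}(r,r')|\lesssim ye^{-\delta(r+r')}$.

For $0<|\zeta|<1$, the inverse of $\zeta+\zeta^{-1}-\mathsf J$ has entries

$$\mathsf G_\zeta(r,r')=\zeta^{|r-r'|+1}\sum_{j=0}^{\min(r,r')-1}\zeta^{2j}.$$

We use this polynomial formula for all $\zeta$. Note that $\mathsf G_\zeta\mathsf e=(\zeta^r)_{r\ge1}$.

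*The disc $\mathcal Z_{\rm b}$.* Let $\mathcal B_\pm$ be the spaces of sequences $\mathsf x$ with $(e^{\pm\delta r/4}\mathsf x(r))_r\in\ell^2$. On $\mathcal Z_{\rm b}$, the operator $\mathsf G_\zeta:\mathcal B_+\to\mathcal B_-$ is analytic and has norm at most $C$.

Let $\mathcal E_s$ be the filled ellipse $\{\zeta+\zeta^{-1}:e^{-s}\le|\zeta|\le1\}$. Then $\tilde g=O(y)$ on $\mathcal E_{3\delta/4}$. For $|\xi-2|\le\epsilon_0$, consider the equation $\xi'=\xi+\tilde g(\xi)$, in which $\tilde g$ depends on $\xi'$ through $z$. By Rouché's theorem it has a unique solution $\xi'=\Xi(\xi,q)$ in $|\xi'-2|<3\epsilon_0$. For this value,

$$\xi'-s-\tilde g(s)=(\xi-s)\,U(s),\qquad U(s)=1+\frac{\tilde g(\xi)-\tilde g(s)}{\xi-s}=1+O(y)\quad\text{on }\mathcal E_{\delta/2}.$$

By (2.3), $U(\mathsf J)^{-1}=1+O(y)$ on both $\mathcal B_+$ and $\ell^2$. Taking $\xi=\zeta+\zeta^{-1}$ in (5.2), we get

$$\frac{U(\mathsf J)^{-1}\mathsf D(1-\mathsf M)}{q(1+cz)}=\xi-\mathsf J-\mathsf R'-\alpha\,\mathsf e\mathsf e^\top,\qquad\|\mathsf R'\|_{\mathcal B_-\to\mathcal B_+}\lesssim y.\tag{5.3}$$

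*The disc $\mathcal Z_{\rm p}$.* Here $|\zeta|\le1-\epsilon_0/3$, so $\mathsf G_\zeta$ has norm at most $C$ on $\ell^2$. Then (5.3) holds with $\mathcal B_\pm=\ell^2$, $\xi'=\xi$, $U=1$ and $\mathsf R'=\tilde g(\mathsf J)+\tilde{\mathsf R}$.

In both cases, put

$$\mathsf G'=(1-\mathsf G_\zeta\mathsf R')^{-1}\mathsf G_\zeta=\mathsf G_\zeta+O(y),\qquad\mathsf L'=U(\mathsf J)^{-1}\mathsf D\mathsf L=(1-q\alpha)\mathsf e+O(y).$$

The first estimate is for operators $\mathcal B_+\to\mathcal B_-$, and the second is in $\mathcal B_+$. For $|\zeta|<1$, the identity $\mathsf G'=\mathsf G_\zeta+\mathsf G_\zeta\mathsf R'(1-\mathsf G_\zeta\mathsf R')^{-1}\mathsf G_\zeta$ shows that $\mathsf G'$ is bounded on $\ell^2$, where it inverts $\xi-\mathsf J-\mathsf R'$. Rank-one inversion in (5.3) now gives (5.1), with

$$\Delta=1-\alpha\,\mathsf e^\top\mathsf G'\mathsf e,\qquad N=\Delta\,\mathsf L^\top\mathsf G'\mathsf L'+\alpha\,(\mathsf L^\top\mathsf G'\mathsf e)(\mathsf e^\top\mathsf G'\mathsf L').$$

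The stated estimates follow from $\mathsf e^\top\mathsf G_\zeta\mathsf e=\zeta$ and $\mathsf f^\top\mathsf G_\zeta\mathsf e=\zeta/(1-q\zeta)$. ∎

### 5.2. The dominant singularity

Using the disc $\mathcal Z_{\rm b}$, define

$$z_{\rm b}(q)=z(1,q),\qquad\tilde\alpha=1-\Delta(1,q)=\alpha(q)(1+O(y)).$$

For the rest of the section, we work in $\mathcal Z_{\rm b}$ if $\alpha_0\le1+\epsilon_0$, and in $\mathcal Z_{\rm p}$ otherwise.

If $\alpha_0<1-\epsilon_0$, then $\Delta$ has no zero with $|\zeta|\le1$. Otherwise, Rouché's theorem gives exactly one zero $\zeta_{\rm p}(q)=1/\alpha(q)+O(y)$ in the disc, and we set $z_{\rm p}(q)=z(\zeta_{\rm p}(q),q)$. At $q_0$ this zero is real, and $\partial_\zeta\Delta<0$ there. Hence $1-\zeta_{\rm p}$ has the same sign as $\tilde\alpha-1$.

Put $\Lambda_\bullet=-\log z_\bullet$. We have

$$\frac{\varphi'(\xi)}{\varphi(\xi)}=\frac{cq}{1+c^2q^2+cq\xi}+\frac q{1+q^2-q\xi}.\tag{5.4}$$

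At $\xi=\alpha+\alpha^{-1}$, the last denominator equals $(1-q\alpha)(1-q/\alpha)$. Together with (4.2) and Lemma 5.1, this gives

$$\Lambda_\bullet=h_\bullet(\log q)+O(yq_0)\qquad\text{on }\mathcal Q.\tag{5.5}$$

By Cauchy's estimates, (5.5) can be differentiated in $u$. Since $du/dv=\tanh v$, (4.3) yields

$$\Lambda_\bullet'(v)=(1+O(y))\,h_\bullet'\tanh v,\qquad\Lambda_\bullet''(v)=h_\bullet''\tanh^2v+\frac{h_\bullet'}{\cosh^2v}+O(yq_0)\gtrsim q_0.\tag{5.6}$$

Cauchy's estimates also give $|\Lambda_\bullet'''|\lesssim q_0$ within distance $\epsilon_1/4$ of $v$. Therefore

$$\operatorname{Re}\Lambda_\bullet(v+i\theta)\le\Lambda_\bullet(v)-\tfrac14\Lambda_\bullet''(v)\,\theta^2\qquad\text{for }|\theta|\le y^{1/4}.\tag{5.7}$$

Let $z_*=z_{\rm p}(q_0)$ if $\tilde\alpha(v)>1$, and $z_*=z_{\rm b}(q_0)$ otherwise. Define $\Lambda(v)=-\log z_*$. By (5.5),

$$z_*=1/\lambda+O(yq_0).\tag{5.8}$$

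If $\tilde\alpha(v)>1$, then $z_*<z_{\rm b}(q_0)$. In $\mathcal Z_{\rm b}$, this holds because $z$ is strictly decreasing in real $\xi$. In $\mathcal Z_{\rm p}$, it follows from (5.5), since (5.4) gives $h_{\rm p}-h_{\rm b}\ge q_0(\xi_\alpha-2)$.

**Lemma 5.2.** *Let $|z|\le z_*$, $|\theta|\le\pi/2$ and $q=q(v+i\theta)$. Unless $(z,\theta)=(z_*,0)$, the operator $1-\mathsf M(z,q)$ is invertible on $\ell^2$.*

*Proof.* If $|\theta|\ge y^{1/4}$, then Lemma 4.2 and (5.8) give $\|\mathsf M\|\le z_*\|\mathsf M_0(q)\|+O(y^2)<1$.

Assume $|\theta|\le y^{1/4}$. Then $|q-q_0|\le q_0y^{1/4}$, so $\|\mathsf M-z\mathsf M_0(q_0)\|\lesssim q_0y^{1/4}$. If $z$ is at distance at least $q_0y^{1/8}$ from the ray $[1/\lambda,\infty)$, the spectral theorem gives

$$\|(1-z\mathsf M_0(q_0))^{-1}\|\le4/(q_0y^{1/8}),$$

and a Neumann series inverts $1-\mathsf M$.

In the remaining case, $|z-1/\lambda|\le3q_0y^{1/8}$. The inverse of the map $\xi'\mapsto1/\varphi(\xi')$ has derivative

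$$-\frac{E(1+cq^2)}{q(1+cz)^2}=O(1/q_0).$$

Hence $z=1/\varphi(\Xi(\xi,q))$ for some $\xi=\xi_\alpha+O(y^{1/8})$. Write $\xi=\zeta+\zeta^{-1}$ with $|\zeta|\le1$. Then $\zeta=\zeta_\alpha+O(y^{1/16})$ lies in our disc. By Lemma 5.1, only two possibilities have to be excluded.

*Suppose $|\zeta|=1$.* Then we are in $\mathcal Z_{\rm b}$, and $\xi\le2$ is real. By (5.4) and $\partial_\xi\Xi=1+O(y)$, we have $\operatorname{Re}\partial_\xi\log z<0$ on $[\xi,2]$. Combined with (5.7), this gives

$$|z|\ge|z_{\rm b}(q)|\ge z_{\rm b}(q_0)\ge z_*.$$

Equality throughout forces $\theta=0$ and $z=z_*$.

*Suppose $|\zeta|<1$ and $\Delta(\zeta,q)=0$.* Then $z=z_{\rm p}(q)$. If $\zeta_{\rm p}(q_0)\le1$, then $z_{\rm p}(q_0)=z_*$, and (5.7) again forces $(z,\theta)=(z_*,0)$.

If instead $\zeta_{\rm p}(q_0)>1$, we use that $\zeta_{\rm p}$ is bounded, analytic in $v$, and real for real $v$. This gives $1>\operatorname{Re}\zeta_{\rm p}(q)\ge\zeta_{\rm p}(q_0)-C\theta^2$. In particular $\theta\ne0$, and

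$$\Lambda_{\rm p}(v)-\Lambda_{\rm b}(v)\lesssim q_0\,(\zeta_{\rm p}(q_0)-1)^2\lesssim q_0\theta^4.$$

By (5.6) and (5.7), $\operatorname{Re}\Lambda_{\rm p}(v+i\theta)<\Lambda_{\rm b}(v)$. This means that $|z|>z_*$, a contradiction. ∎

### 5.3. The local limit theorem

In this subsection $\beta,K,v$ are fixed. All constants, including those in $O(\cdot)$, may depend on them.

We use the transfer theorem of Flajolet and Odlyzko [13]. If $f$ is analytic in $\{|Z|<1+\eta\}\setminus[1,\infty)$ and $|f(Z)|\le M|1-Z|^s$ there, then its $n$-th Taylor coefficient is at most $C(\eta,s)Mn^{-s-1}$ in modulus.

By Lemma 5.2 and compactness, for each $\eta>0$ there is $\eta'>0$ such that (2.4) continues $\widehat F(z,v')$ analytically to

$$|z|\le z_*+\eta',\qquad|z-z_*|\ge\eta,\qquad|v'-v|\le\eta'.\tag{5.9}$$

In $|z-z_*|\le2\eta$ we use (5.1). The estimates below are uniform for $v'$ in a small complex neighborhood of $v$. In each of them, $a(v')$ denotes an analytic function with $a(v)>0$.

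**The case $\tilde\alpha(v)>1$.** At $\zeta_{\rm p}(q_0)<1$ we have $\partial_\zeta z>0$, $\partial_\zeta\Delta<0$ and $N>0$. So $\widehat F$ has a simple pole at $z_{\rm p}$, and

$$F_n(v')=e^{n\Lambda_{\rm p}(v')}\big(a(v')+o(1)\big).\tag{5.10}$$

In the other two cases, $z_*=z_{\rm b}(q_0)$. Since $\xi-2=(1-\zeta)^2/\zeta$ and $\partial_\xi z<0$, the quantity $\kappa=\sqrt{1-z/z_{\rm b}(q)}$ is an analytic coordinate near $\zeta=1$. We choose its sign so that $\partial_\zeta\kappa<0$ at $(1,q_0)$.

When $v'=v$, $|z|\le z_*$ and $\eta\le|z-z_*|\le2\eta$ with $\eta$ small, the principal square root corresponds to $|\zeta|<1$. This persists on the whole overlap with (5.9) if $\eta'$ is small. Thus (5.1) continues $\widehat F$ meromorphically to a disc slit along $z_{\rm b}\cdot[1,\infty)$.

**The case $\tilde\alpha(v)<1$.** Here $\Delta(1,q_0)>0$. By Lemma 5.1, the value of $\Delta\,\partial_\zeta N-N\,\partial_\zeta\Delta$ at $(1,q_0)$ is within $CE^Cy$, with absolute $C$, of

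$$\frac{(1-q_0\alpha_0)^2}{(1-q_0)^2}.$$

By (4.2) it is positive. Both $z$ and $F^\circ$ are even in $\kappa$, so

$$\widehat F=\widehat F\big|_{\kappa=0}-2\sqrt\pi\,a(v')\,\kappa+O(|\kappa|^2).$$

The transfer theorem gives

$$F_n(v')=e^{n\Lambda_{\rm b}(v')}\,n^{-3/2}\big(a(v')+o(1)\big).\tag{5.11}$$

**The case $\tilde\alpha(v)=1$.** Let $\kappa_{\rm p}(v')$ be the value of $\kappa$ at $\zeta_{\rm p}$. It is analytic, real for real $v'$, and zero at $v$. Now $\widehat F-a(v')/(\kappa-\kappa_{\rm p})$ is bounded and analytic in the slit disc. Expanding the fraction in powers of $1-\kappa$ gives

$$F_n(v')=e^{n\Lambda_{\rm b}(v')}\Big(a(v')\sum_{j=1}^n\frac{\pi_{n,j}}{(1-\kappa_{\rm p}(v'))^{j+1}}+O(1/n)\Big).\tag{5.12}$$

Here $\pi_{n,j}$ is the coefficient of $Z^n$ in $(1-\sqrt{1-Z})^j$. It is the probability that simple random walk makes its $j$-th return at time $2n$:

$$\pi_{n,j}=\frac j{2n-j}\binom{2n}n4^{-n}\prod_{i=0}^{j-1}\Big(1-\frac i{2n-i}\Big)\le\frac j{n^{3/2}}\,e^{-j(j-1)/(4n)}.$$

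Write $\kappa_{\rm p}(v+i\theta)=ib\theta+O(\theta^2)$ with $b$ real. For $v'=v+i\theta$, the sum in (5.12) is $O(n^{-1/2}e^{Cn\theta^4})$. For $\theta=\vartheta/\sqrt n$ with $\vartheta$ fixed, $\sqrt n$ times this sum converges to

$$\int_0^\infty\frac s{2\sqrt\pi}\,e^{-s^2/4+ib\vartheta s}\,ds.\tag{5.13}$$

*Proof of Proposition 3.1.* Part (i) follows from the definition of $\tilde\alpha$, Cauchy's estimates and (5.6).

For (ii), note that $\tilde\alpha$ is analytic and $\tilde\alpha(0)<1$, so $\tilde\alpha=1$ at only finitely many points. Near a point with $\tilde\alpha>1$, (5.10) shows that $\Lambda=\lim\frac1n\log F_n$ coincides with the analytic function $\Lambda_{\rm p}$ constructed at that point. At a point with $\tilde\alpha=1$, the functions $\Lambda_{\rm p}$ and $\Lambda_{\rm b}$ have the same value and derivative, because their difference is $O((\zeta_{\rm p}-1)^2)$.

Hence $\Lambda$ is $C^1$, and it is strictly convex by (5.6). The comparison with $\Lambda_{\rm b}$ was shown after (5.8). The claims at $0$ and $v_1$ follow from (5.6), since $h_\bullet'>3$ at $q=\frac23$ by (4.3).

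For (iii), Fourier inversion gives

$$y^{-2n}e^{2vm-n\Lambda(v)}F(n,m)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-n\Lambda(v)-2im\theta}F_n(v+i\theta)\,d\theta.$$

For any fixed $\theta_0>0$, the range $|\theta|\ge\theta_0$ contributes an exponentially small amount, by Lemma 5.2 and compactness. In the remaining range, take $\theta_0$ small, insert (5.10), (5.11) or (5.12), and substitute $\theta=\vartheta/\sqrt n$.

Since $2m-n\Lambda'(v)$ is bounded, the exponential factor converges to $\exp(-\frac12\Lambda_\bullet''(v)\vartheta^2)$. Dominated convergence applies by (5.7). This gives the exponents $\frac12$, $2$ and $1$, respectively. In the first two cases the limiting constant is a positive Gaussian integral. In the third, by (5.13), it is a positive multiple of

$$\int_0^\infty s\,\exp\Big(-\frac{s^2}4-\frac{b^2s^2}{2\Lambda_{\rm b}''(v)}\Big)\,ds>0.\qquad∎$$

## 6. Proofs of Theorems 1.2 and 1.3

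### 6.1. Proof of Theorem 1.2

By (5.2) and the definition of $\Xi$, the point $z_{\rm b}$ solves

$$1-z\lambda_{\rm b}(q)-g(2)=0.$$

Since $\lambda_{\rm b}\ge1$ and $g(2)=O(y^2)$, Rouché's theorem shows that it is the only root in $|z|<\frac32$, and that it is simple.

With $K=J\beta$, every weight in Section 2 is analytic in $\beta$, and its modulus depends on $\beta$ only through $\operatorname{Re}\beta$. So the equation above is jointly analytic in $(z,v,\beta)$. By the implicit function theorem, $\Lambda_{\rm b}$ is jointly real-analytic in $(v,\beta)$.

By symmetry and homogeneity, we may take $x=(1,\rho)$ with $0<\rho\le1$. Put

$$\nu_{\rm b}=-2\log y+\max_{v\in[0,v_1]}\big(2v\rho-\Lambda_{\rm b}(v)\big).$$

By Proposition 3.1 the maximum is interior and nondegenerate. Hence $\nu_{\rm b}$ is real-analytic in $\beta\in(\beta_0,\infty)$. By (3.1) and Proposition 3.1(ii),

$$\nu(x)=\nu_{\rm b}\quad\text{if }\rho<\rho_*,\qquad\qquad\nu(x)<\nu_{\rm b}\quad\text{if }\rho>\rho_*.$$

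We may assume $J_0\le1/(4\beta_0)$. For $\beta\in(\beta_0,2\beta_0)$ we then have $c\le e-1<2$, so $\rho_*=\infty$ by (3.3). As $\beta\to\infty$ we have $\Theta(J\beta)\to\infty$, so $\rho_*\to0$ by Theorem 1.1. Thus $\nu(x)-\nu_{\rm b}$ vanishes on an interval without vanishing identically, and cannot be real-analytic. ∎

### 6.2. Proof of Theorem 1.3

Sections 3–5 use only (2.2), Proposition 2.2 and the lattice symmetries. It therefore suffices to extend Section 2.

For each new pair, expand

$$e^{-K_{x-x'}\mathbf 1_{\{\sigma_x\ne\sigma_{x'}\}}}=1+(e^{-K_{x-x'}}-1)\mathbf 1_{\{\sigma_x\ne\sigma_{x'}\}},$$

and call the pair a *link* when the second term is chosen. Its *frame* is the multigraph formed by two copies of the dual 4-cycle around each site of the smallest rectangle containing $x$ and $x'$.

A contour is now a connected component of the superposition of the original dual edges and the frames, together with its links. Whether $\sigma_x\ne\sigma_{x'}$ can be read from the original edges within the frame. So the weight of a configuration is again a product over vertex-disjoint contours, each of which is a connected multigraph with even degrees.

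We include frame edges in $H$, in $V$, and in the definition of a simple column. They come in pairs, so they do not affect enclosure. A frame crosses each column that it meets at least four times. It is therefore never cut, and it cannot occur in any of the pieces computed in Step 4 of Proposition 2.2. The factorization and the leading terms are unchanged.

A frame has at most $8(R+1)^2$ edges. Given $\eta_R>0$, we can thus choose $C_R$ so that (2.1) holds for $|\operatorname{wt}(\gamma)|$ with an extra factor $\eta_R$ per frame edge. For small $\eta_R$, Lemma 2.1 holds with this extra factor and with absolute constants, as shown at the end of Appendix A. Steps 1–3 of Proposition 2.2 use only these two bounds, the factorization, connectivity and parity, so they apply verbatim. ∎

## Appendix A. Proof of Lemma 2.1

We use the Kotecký–Preiss criterion in the form of [14, Thm. 5.4]. Suppose that a polymer system has weights $W\ge0$ and a function $\mathfrak a>0$ such that, for every polymer $\gamma_*$,

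$$\sum_{\gamma\text{ meets }\gamma_*}W(\gamma)e^{\mathfrak a(\gamma)}\le\mathfrak a(\gamma_*).$$

Then the cluster expansion converges absolutely for all weights of modulus at most $W$, and

$$\sum_{k\ge0}\frac1{k!}\sum_{\gamma_1,\dots,\gamma_k}|\phi(\gamma_*,\gamma_1,\dots,\gamma_k)|\prod_{i=1}^kW(\gamma_i)\le e^{\mathfrak a(\gamma_*)}.\tag{A.1}$$

As polymers, take all contours and all connected roots with two ends in the given region. Give them the weights $W=t_0^H\,0.9^V$, and let $\mathfrak a(\gamma)$ be $\delta$ times the number of vertices of $\gamma$.

All degrees are at least two. Hence $We^{\mathfrak a}$ is at most the product of $0.91$ per vertical edge and $2\sqrt{t_0}$ per horizontal edge or end. In a trail, consecutive vertical steps go in the same direction. The total weight of a vertical run, possibly empty, is $1.91/0.09<22$. So the trails from a given vertex that have exactly $k$ horizontal steps have total weight at most $22\,(88\sqrt{t_0})^k$.

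A contour through a given vertex is covered by one trail from that vertex. A root with two ends is covered by two such trails. Each of these trails has a horizontal step. Thus the sum of $We^{\mathfrak a}$ over polymers through a given vertex is at most $C\sqrt{t_0}$, which is at most $\delta$ for small $t_0$. This verifies the criterion. It also allows $\gamma_*$ to be a root with four ends, which we may add to the system with weight zero.

Now apply (A.1), where $\gamma_*$ is a contour through the given vertex or the root containing the given ends. The sum in the lemma is at most

$$\sum_{\gamma_*}t_0^{H(\gamma_*)}\,0.9^{V(\gamma_*)}\,e^{\mathfrak a(\gamma_*)}.$$

By the Euler circuit argument in Step 2 of Proposition 2.2, each $\gamma_*$ is covered by at most two trails with prescribed starting points. This sum is therefore at most $C$.

In the setting of Section 6.2, label each step along a frame edge by its direction and its link. The labelled trails determine the polymer, and the number of labels available at a vertex is bounded in terms of $R$. Choose $\eta_R$ so that these steps have total weight at most $\sqrt{t_0}$, and count them together with the horizontal steps. The remaining vertical steps use distinct original edges, so they still form monotone runs. The same argument then applies with $110$ in place of $88$. ∎
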